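# Prime ideals in mod-$p$ Iwasawa algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the prime ideals of the mod-$p$ Iwasawa algebra of every $p$-valuable group: all are completely prime, and the faithful ones are controlled by the centre. For an arbitrary compact $p$-adic analytic group we prove a corresponding structure theorem in terms of induced ideals. If the Lie algebra is simple and there is no non-trivial finite normal subgroup, then every non-zero two-sided ideal of the mod-$p$ or the rational Iwasawa algebra has finite codimension. This answers questions of Ardakov and Brown. We also show that the conjectured classification for soluble groups is false in characteristic zero.

## 1. Introduction

Throughout, $p$ is any prime, $k$ is any field of characteristic $p$, and $G$ is a compact $p$-adic analytic group with $\mathbb Q_p$-Lie algebra $\mathfrak g$. We write $kG$ or $k[[G]]$ for the completed group algebra. For a finite extension $K/\mathbb Q_p$ with ring of integers $\mathcal O$, we put $KG=K\otimes_{\mathcal O}\mathcal OG$.

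For a prime ideal $P$, let $P^\dagger=\{g\in G: g-1\in P\}$. The prime $P$ is *faithful* if $P^\dagger=1$. A closed subgroup $C$ *controls* a right ideal $I$ if $I=(I\cap kC)kG$. Let $\Delta(G)$ be the group of elements with open centraliser, and define $\nabla(P)\le G$ by
$$\nabla(P)/P^\dagger=\Delta(G/P^\dagger).$$
A closed normal subgroup $N$ is *isolated* if $G/N$ is torsion-free.

### The problem and previous results

Ardakov and Brown [AB] asked whether $\mathbb F_pG$ can have a non-zero, non-maximal prime ideal when $G$ is uniform and $\mathfrak g$ is simple (Question J). For soluble uniform $G$, they asked whether all primes are completely prime (Question N(i)), and they asked for a control theorem for faithful primes (Question O). The expectation that faithful primes are controlled by the centre has become the main conjecture of the subject; see [J, Conjecture 1.2] and [JW, Conjecture A].

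The best previous results are as follows (see also the 2026 account in [JW, §1]).

- **Control in characteristic $p$.** Ardakov [A3] proved the conjecture for nilpotent groups. Jones proved it for groups $\mathbb Z_p^d\rtimes\mathbb Z_p$ (see [J, §1.1]). Woods [W] extended the nilpotent theory to nilpotent-by-finite groups, for $p>2$ and $k$ finite.
- **Simple $\mathfrak g$, characteristic $p$.** Ardakov, Wei and Zhang [AWZ] answered Question J for congruence subgroups of $\mathrm{SL}_2(\mathbb Z_p)$. For Chevalley type and suitable $p$, Ardakov and Wadsley [AW1] showed that a proper quotient of $kG$ has homological grade at least $2h^\vee-2$, where $h^\vee$ is the dual Coxeter number.
- **Simple $\mathfrak g$, characteristic $0$.** Following the programme of [AW2], Mann proved that non-zero ideals of $KG$ have finite codimension in split types $A$ and $D$ (see [M] and [JW, §1]).

### New results

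**Theorem A.** *Suppose that $\mathfrak g$ is simple (non-abelian) and that $G$ has no non-trivial finite normal subgroup. Then every non-zero two-sided ideal of $kG$, and of $KG$, has finite codimension.*

There is no restriction on $p$ or on the type. The Lie algebra need not be split or absolutely simple.

**Theorem B.** *Let $G$ be $p$-valuable (for example, uniform).*

1. *Every faithful prime ideal of $kG$ is controlled by the centre $Z(G)$.*
2. *The primes of $kG$ correspond bijectively to the pairs $(N,\mathfrak p)$, where $N$ is an isolated normal subgroup and $\mathfrak p$ is a faithful prime of the commutative ring $k[[Z(G/N)]]$. The prime attached to $(N,\mathfrak p)$ is the preimage $P(N,\mathfrak p)$ of $\mathfrak p\,k[[G/N]]$.*
3. *Every prime ideal of $kG$ is completely prime.*
4. *The ring $kG$ is catenary, and $\operatorname{ht}P(N,\mathfrak p)=\ell(N)+\operatorname{ht}\mathfrak p$, where $\ell(N)$ is the length of $\operatorname{Lie}N$ as a $\mathfrak g$-module.*

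For example, if $G$ is $p$-valuable and $\mathfrak g$ is semisimple with $r$ simple factors, then $kG$ has exactly $2^r$ primes.

Both theorems follow from the next one. For an open subgroup $S$ and an ideal $T$ of $kS$, the *induced ideal* is $T^G=\bigcap_{g\in G}g(TkG)g^{-1}$.

**Theorem C.** *Let $G$ be any compact $p$-adic analytic group, and let $P$ be a prime ideal of $kG$.*

1. *There are an open subgroup $S$ and a prime $T$ of $kS$ such that $P=T^G$ and $T$ is controlled by $\nabla(T)\le S$.*
2. *If every ideal of $\mathfrak g$ is $\operatorname{Ad}(G)$-stable, then $P$ is controlled by $\nabla(P)$.*

Conjecture 1.2 of [J] concerns all primes of $\mathcal OG$ for soluble uniform $G$. Theorem B proves it for the primes containing $p$. For the other primes it is false.

**Theorem D.** *For every odd $p$ there are a metabelian uniform group $G$ of dimension $4$ and a faithful prime of $\mathbb Z_pG$ that is not controlled by $Z(G)$ and is not virtually standard in the sense of [J].*

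This group is not nilpotent. We do not address the nilpotent case in characteristic zero.

### Method

We follow the strategy of Woods [W], which adapts work of Roseblade [R] and Lorenz–Passman [LP]. One proves a control theorem over a well-chosen open normal subgroup. One then recovers an arbitrary prime by induction from a stabiliser ("vertices and sources"), and reads off heights from $P^\dagger$ and a central prime. In [W] the first step rests on Ardakov's theorem, which requires nilpotence. We replace it by Theorem 3.1, which holds for all $G$.

The idea is that, in a uniform group, $p^n$-th powers differ from $1$ by terms of filtration degree at least $p^n$, but commute up to terms of degree at least $p^{2n}$. Dividing degrees by $p^n$ and letting $n\to\infty$ gives a filtration on a *commutative* ring, where Frobenius is available.

The use of growth rates of $u^{p^n}-1$, and of the action of locally constant functions on $kG$, comes from Ardakov [A2, A3]. Proposition 3.4 is a noncommutative relative of Chai's separation of variables by high powers of Frobenius [C].

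## 2. Preliminaries

We use the following standard facts. Theorem C is trivial for finite groups, so in §§2–4 we may assume that $d=\dim G\ge1$.

**Uniform groups** [DDMS, Chapters 1, 3, 4, 8, 9]. The group $G$ has an open normal uniform subgroup $U$. Let $L\subset\mathfrak g$ be its Lie lattice. There is a bijection $\exp:L\to U$, and $\exp({}^ga)=g\exp(a)g^{-1}$, where ${}^ga=\operatorname{Ad}(g)a$. Hence $\Delta(G)$ is the kernel of the action of $G$ on $L$.

The groups $U_n=\exp(p^nL)=\{u^{p^n}:u\in U\}$ are uniform and normal in $G$, and they form a base of neighbourhoods of $1$. If $u_1,\dots,u_d$ generate $U$ topologically, then their $p^n$-th powers generate $U_n$. Moreover:

- **(U1)** $[U_m,U_n]\subseteq U_{m+n}$.
- **(U2)** $\exp(p^n(a+b))\equiv\exp(p^na)\exp(p^nb)\pmod{U_{2n}}$ for $a,b\in L$.
- **(U3)** If $L'$ is an ideal of $L$ with $L/L'$ torsion-free, then $\exp L'$ is a closed normal uniform subgroup of $U$. The quotient is uniform with Lie lattice $L/L'$.

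**Iwasawa algebras** [DDMS, Chapter 7], [LvO, Chapter II]. Let $\mathfrak m$ and $\mathfrak m_t$ be the augmentation ideals of $kU$ and $kU_t$. The ring $kU$ is local and $\mathfrak m$-adically complete. Its graded ring is $k[X_1,\dots,X_d]$, where $X_l$ is the symbol of $u_l-1$. Hence $kG$ is noetherian, its one-sided ideals are closed, and the Artin–Rees lemma holds:

- **(AR)** If $Y'\subseteq Y$ are finitely generated left $kU$-modules, then there is $e$ with $Y'\cap\mathfrak m^{i+e}Y\subseteq\mathfrak m^iY'$ for all $i$.

**Crossed products** [Pa, Lemmas 14.1, 14.2 and Theorem 14.7].

- **(CP)** Let $V$ be open and normal in $G$, and let $P$ be a prime of $kG$. The minimal primes over $P\cap kV$ form one finite $G$-orbit, with intersection $P\cap kV$. If $Q$ is one of them and $S$ is its stabiliser, then $P=T^G$ for a prime $T$ of $kS$ with $T\cap kV=Q$.

**Lemma 2.1.** *Let $q=p^t$. Then $\mathfrak m^{dq}\subseteq\sum_l(u_l^q-1)kU$, and for all $i\ge0$,*
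$$\mathfrak m^{q(i+d)}\subseteq\mathfrak m_t^i\,kU\subseteq\mathfrak m^{qi}.$$

*Proof.* The elements $u_l^q-1=(u_l-1)^q$ generate $\mathfrak m_t$. This gives the last inclusion. If $j\ge dq$, every monomial of degree $j$ is divisible by some $X_l^q$, so
$$\mathfrak m^j=\sum_l(u_l^q-1)\mathfrak m^{j-q}+\mathfrak m^{j+1}.$$
By Nakayama's lemma the last summand can be omitted. The other two inclusions follow. ∎

Let $\varphi:G\to\mathbb F_p$ be locally constant, say constant on the cosets of $U_t$. Write $x\in kG$ as $\sum_g gx_g$, where $g$ runs over coset representatives and $x_g\in kU_t$. Put
$$\varphi\cdot x=\sum_g\varphi(g)\,gx_g.$$
This is independent of the choices. It makes $kG$ a module over the ring $C^\infty(G)$ of locally constant $\mathbb F_p$-valued functions. The following criterion is due to Ardakov [A2]; we include a proof.

**Lemma 2.2.** *A closed normal subgroup $C$ controls a right ideal $I$ if and only if $C^\infty(G/C)\cdot I\subseteq I$. In particular, an intersection of right ideals controlled by $C$ is controlled by $C$.*

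*Proof.* Elements of $C^\infty(G/C)$ act by left $kC$-linear maps. This proves necessity.

Conversely, suppose that $I$ is stable, and put $V_t=CU_t$. Then $I=\bigoplus_{g\in G/V_t}(I\cap kV_t)g$. Let $I_t$ be the image of $I\cap kV_t$ in $k[V_t/U_t]=k[C/(C\cap U_t)]$. We have $I\cap kV_t=(I\cap kV_{t+1})kV_t$, and $V_{t+1}$ maps onto $V_t/U_t$. So $I_{t+1}\to I_t$ is onto.

Therefore $\mathfrak a=\varprojlim I_t\subseteq kC$ maps onto each $I_t$. The closed right ideals $\mathfrak a\,kG$ and $I$ have the same image in every $k[G/U_t]$, so they are equal. ∎

## 3. The control theorem

**Theorem 3.1.** *Let $U$ be an open normal uniform subgroup of $G$. Let $P$ be a prime of $kG$ such that $P\cap kU_t$ is prime for every $t\ge0$. Then $P$ is controlled by $\nabla(P)$.*

The hypothesis is a variant of Ardakov's non-splitting condition [A3]. We keep it throughout this section.

Put $R=kG/P$. We use the same symbols for elements of $kG$ and their images in $R$. The following remark uses only that $R$ is prime.

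**(∗)** *Let $I$ be a non-zero $G$-stable ideal of the image of $kU_t$ in $R$. If $r\in R$ and $Ir=0$, then $r=0$.*

Indeed, $RI=IR$ is a non-zero two-sided ideal that annihilates $r$.

The ideals $\mathfrak m^iR=R\mathfrak m^i$ define a filtration
$$w(r)=\sup\{i: r\in\mathfrak m^iR\}.$$
It satisfies $w(rr')\ge w(r)+w(r')$, and it is invariant under left and right multiplication by $G$. By Nakayama's lemma, $w(1)=0$. On $R^m$, let $w$ be the minimum over the coordinates.

**Lemma 3.2.** *Let $B\subseteq R$ be a left $kU_t$-submodule, and let $\psi:B\to R^m$ be an injective $kU_t$-linear map. There is a constant $c$ such that $w(\psi(y))\le w(y)+c$ for all $y\in B$.*

*Proof.* By (AR) for $kU_t$, there is $e$ with $\psi(B)\cap\mathfrak m_t^{i+e}R^m\subseteq\mathfrak m_t^i\psi(B)$ for all $i$. Put $q=p^t$, and suppose that $w(\psi(y))\ge q(i+e+d)$. By Lemma 2.1, $\psi(y)\in\mathfrak m_t^{i+e}R^m$. Injectivity gives $y\in\mathfrak m_t^iB$, so $w(y)\ge qi$. Thus $c=q(e+d+1)$ works. ∎

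### The limit filtration

Let $A=\mathbb F_p[L]$ be the ordinary, uncompleted group algebra of the **additive** group $L$, with basis $[a]$ for $a\in L$. It is commutative. Let $M=A\otimes_{\mathbb F_p}R$, regarded as an $A$-module. Define $\mathbb F_p$-linear maps
$$\theta_n:M\to R,\qquad [a]\otimes r\mapsto\exp(p^na)\,r,$$
$$\Phi:M\to M,\qquad f\otimes r\mapsto f^p\otimes r.$$
For $f\in A$, write $\theta_n(f)=\theta_n(f\otimes1)$. Then $\theta_n(f\otimes r)=\theta_n(f)r$. Since $[a]^p=[pa]$, we have $\theta_n\Phi=\theta_{n+1}$.

By Lemma 2.1, the kernel of $kU\to k[U/U_j]$ lies in $\mathfrak m^{p^j}$. So (U2) and (U1) give, for $f\in A$, $F\in M$ and $y\in kU_t$,
$$w\big(\theta_n(fF)-\theta_n(f)\theta_n(F)\big)\ge p^{2n},\tag{1}$$
$$w\big(y\,\theta_n(f)-\theta_n(f)\,y\big)\ge p^{n+t}.\tag{2}$$

Define
$$\nu(F)=\liminf_{n\to\infty}\frac{w(\theta_n(F))}{p^n}\in[0,\infty],\qquad \nu(f)=\nu(f\otimes1).$$
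Then
$$\nu(F+F')\ge\min\{\nu(F),\nu(F')\},\qquad \nu(fF)\ge\nu(f)+\nu(F),\qquad \nu(\Phi F)=p\,\nu(F).\tag{3}$$
The middle inequality follows from (1), because $p^{2n}/p^n\to\infty$.

For real $s\ge0$, let $A_{\ge s}$, $A_{>s}$, $M_{\ge s}$ and $M_{>s}$ be the sets on which $\nu$ satisfies the indicated inequality. By (3), these are ideals of $A$ and submodules of $M$, respectively.

**Lemma 3.3.** *If $f\in A$ and $0\ne r\in R$, then $\nu(f\otimes r)=\nu(f)$.*

*Proof.* Clearly $\nu(f\otimes r)\ge\nu(f)$. Fix $t$, and let $B$ be the image of $kU_t$ in $R$. By hypothesis, $B$ is a prime ring.

The set $I=\{y\in B:yBr=0\}$ is a two-sided ideal of $B$, and it has finitely many $G$-conjugates. If $I\ne0$, their intersection is non-zero because $B$ is prime. This contradicts (∗). So $I=0$.

Choose $b_1,\dots,b_m\in B$ such that the elements $b_ir$ generate the right ideal $BrR$. Since $I=0$, the map $y\mapsto(yb_1r,\dots,yb_mr)$ is injective on $B$. For $n\ge t$ we have $\theta_n(f)\in B$. Lemma 3.2 and (2) therefore give
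$$w(\theta_n(f))+c\ \ge\ \min_i w(\theta_n(f)b_ir)\ \ge\ \min\{w(\theta_n(f)r),\,p^{n+t}\},$$
where $c$ does not depend on $n$. Dividing by $p^n$ and taking lower limits, we obtain $\nu(f)\ge\min\{\nu(f\otimes r),p^t\}$. Now let $t\to\infty$. ∎

**Proposition 3.4.** *If $r_1,\dots,r_m\in R$ are linearly independent over $\mathbb F_p$ and $f_1,\dots,f_m\in A$, then*
$$\nu\Big(\sum_jf_j\otimes r_j\Big)=\min_j\nu(f_j).$$
*Consequently $M_{\ge s}=A_{\ge s}\otimes R$ for all $s$.*

*Proof.* Put
$$\bar A=\bigoplus_{s\ge0}A_{\ge s}/A_{>s},\qquad \bar M=\bigoplus_{s\ge0}M_{\ge s}/M_{>s}.$$
By (3), $\bar A$ is a commutative graded ring and $\bar M$ is a graded $\bar A$-module. Also, $\Phi$ induces an additive map on $\bar M$ that multiplies degrees by $p$. Since $\nu(f^p)=p\nu(f)$, no non-zero homogeneous element of $\bar A$ is nilpotent.

The natural graded map $\mu:\bar A\otimes_{\mathbb F_p}R\to\bar M$ is $\bar A$-linear, and it satisfies $\mu(b^p\otimes r)=\Phi\mu(b\otimes r)$. We claim that $\mu$ is injective.

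Suppose not. Among all non-zero homogeneous elements of $\ker\mu$, of any degree, choose $\beta=\sum_{j=1}^l b_j\otimes v_j$ with $l$ minimal. The $b_j$ are non-zero and of the same degree, and the $v_j$ are $\mathbb F_p$-independent. By Lemma 3.3, $l\ge2$.

The kernel contains $\sum_j b_j^p\otimes v_j$ and $b_1^{p-1}\beta$. It therefore contains their difference
$$\sum_{j\ge2}(b_j^p-b_1^{p-1}b_j)\otimes v_j.$$
By minimality this element is zero. In particular,
$$\prod_{\alpha\in\mathbb F_p}(b_2-\alpha b_1)=b_2^p-b_1^{p-1}b_2=0.$$

Multiply $b_1$ by these factors one at a time, and let $h$ be the last non-zero product. Then $h$ is a homogeneous multiple of $b_1$, and $hb_2=\alpha hb_1$ for some $\alpha\in\mathbb F_p$. Also $hb_1\ne0$, since $hb_1$ divides $h^2\neq0$. Thus
$$h\beta=hb_1\otimes(v_1+\alpha v_2)+\sum_{j\ge3}hb_j\otimes v_j$$
is a shorter non-zero homogeneous element of $\ker\mu$. This contradiction proves the claim.

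Now let $s=\min_j\nu(f_j)$. If $s=\infty$, the assertion follows from (3) and Lemma 3.3. Otherwise, let $\bar f_j$ be the class of $f_j$ in degree $s$. Then $\sum_j\bar f_j\otimes r_j\ne0$, so its image under $\mu$ is non-zero. This says that $\nu(\sum_jf_j\otimes r_j)=s$. ∎

Next we show that $\nu$ detects every element of $U$ that is non-trivial in $R$.

**Lemma 3.5.** *Let $L_\infty=\{a\in L:\nu([a]-1)=\infty\}$. Then $L_\infty=L\cap\mathfrak n$ for a $G$-stable ideal $\mathfrak n$ of $\mathfrak g$, and $\exp L_\infty=P^\dagger\cap U$. Moreover, $\nabla(P)$ is the kernel of the action of $G$ on $L/L_\infty$.*

*Proof.* The kernel of the homomorphism $L\to(A/A_{\ge s})^\times$ is $G$-stable, and it contains $p^tL$ when $p^t\ge s$. The intersection of these kernels is $L_\infty$, which is therefore a $G$-stable $\mathbb Z_p$-submodule. Since $\nu([pa]-1)=p\nu([a]-1)$, the quotient $L/L_\infty$ is torsion-free. So $L_\infty=L\cap\mathfrak n$ for a $G$-stable subspace $\mathfrak n$, and such a subspace is an ideal.

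By (U3), $N=\exp L_\infty$ is a uniform subgroup, and it is normal in $G$. Clearly $P^\dagger\cap U\subseteq N$.

Suppose that $N\not\subseteq P^\dagger$. Let $\mathfrak m_N$ be the augmentation ideal of $kN$. Then $I=\mathfrak m_NR=R\mathfrak m_N$ is a non-zero ideal of the prime noetherian ring $R$. By Goldie's theorem it contains a regular element $z$. Apply Lemma 3.2 to the map $y\mapsto yz$ on $R$. This gives a constant $c$ with
$$w(z^j)\le cj\quad\text{for all }j.$$

Let $v_1,\dots,v_e$ generate $N$, where $e=\dim N\ge1$. Lemma 2.1 for $N$ gives
$$z^{ep^n}\in\mathfrak m_N^{ep^n}R\subseteq\sum_l(v_l^{p^n}-1)R.$$
Hence $\min_l w(v_l^{p^n}-1)\le ce\,p^n$ for all $n$. But $w(v_l^{p^n}-1)/p^n\to\infty$ for each $l$, by the definition of $L_\infty$. This is a contradiction, so $N=P^\dagger\cap U$.

Finally, $U/N$ is an open normal uniform subgroup of $G/P^\dagger$ with Lie lattice $L/L_\infty$. This gives the last assertion. ∎

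### Proof of Theorem 3.1

Let $\mathcal S=\{\varphi\in C^\infty(G):\varphi\cdot P\subseteq P\}$. This is a subring of $C^\infty(G)$ containing the constants.

Take $a\in L$, a real number $s\ge0$, and an $\mathbb F_p$-linear map $\xi:A\to\mathbb F_p$ that vanishes on $A_{\ge s}$. We claim that the function
$$\varphi(g)=\xi([{}^ga])$$
belongs to $\mathcal S$.

Choose $t$ with $p^t\ge s$. By (2), $[{}^ua']-[a']\in A_{\ge s}$ for all $u\in U_t$ and $a'\in L$. So $\varphi$ is constant on the cosets of $U_t$. Let $x=\sum_g gx_g\in P$, with $x_g\in kU_t$, and put
$$F=\sum_g[{}^ga]\otimes gx_g\in M.$$
In $R$ we have $x=0$ and $\theta_n([{}^ga])\,g=g\,\theta_n([a])$. Therefore
$$\theta_n(F)=\theta_n(F)-x\,\theta_n([a])=\sum_g g\big(\theta_n([a])\,x_g-x_g\,\theta_n([a])\big).$$
By (2), $\nu(F)\ge p^t\ge s$. Proposition 3.4 now gives $F\in A_{\ge s}\otimes R$. Applying $\xi\otimes\mathrm{id}$, we find that $\sum_g\varphi(g)\,gx_g=0$ in $R$. That is, $\varphi\cdot x\in P$. This proves the claim.

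Let $g$ and $g'$ lie in different cosets of $\nabla(P)$. By Lemma 3.5, there is $a\in L$ with ${}^ga-{}^{g'}a\notin L_\infty$. Then $[{}^ga]-[{}^{g'}a]\notin A_{\ge s}$ for some $s$. By the claim, some function in $\mathcal S$ separates $g$ from $g'$.

The sets whose indicator functions lie in $\mathcal S$ form a Boolean algebra $\mathcal B$ of open and closed subsets of $G$. It contains every level set of every $\varphi\in\mathcal S$, since the indicator of $\varphi^{-1}(\alpha)$ is $1-(\varphi-\alpha)^{p-1}$.

Let $Y$ be an open and closed union of cosets of $\nabla(P)$. For $g\in Y$ and $g'\notin Y$, some member of $\mathcal B$ contains $g$ but not $g'$. By compactness of $G\setminus Y$, some member of $\mathcal B$ contains $g$ and lies inside $Y$. By compactness of $Y$, we get $Y\in\mathcal B$. Hence $C^\infty(G/\nabla(P))\subseteq\mathcal S$, and Lemma 2.2 completes the proof. ∎

## 4. Vertices and sources: proof of Theorem C

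Now let $P$ be any prime of $kG$, and put $R=kG/P$.

**Lemma 4.1.** *The open normal uniform subgroup $U$ can be chosen so that, for every minimal prime $Q$ over $P\cap kU$, all the ideals $Q\cap kU_t$ are prime.*

*Proof.* Start with any $U$. Let $\mathcal X_t=\{Q_1,\dots,Q_m\}$ be the set of minimal primes over $P\cap kU_t$. We first show that $m$ is at most the uniform dimension $\rho$ of $R_R$.

Let $I_i$ be the image of $\bigcap_{j\ne i}Q_j$ in $R$. Then $I_i\ne0$, we have $I_jI_i=0$ for $j\ne i$, and $\sum_jI_j$ is $G$-stable. Suppose that $\sum_iy_i=0$ with $y_i\in I_iR$. Then $I_jy_i=0$ for $j\ne i$, and also $I_iy_i\subseteq\sum_{j\ne i}I_iy_j=0$. By (∗), $y_i=0$. So the sum $\sum_iI_iR$ is direct, and $m\le\rho$.

Choose $t_0$ with $p^{t_0}\ge\rho$. Each element of $U$ permutes $\mathcal X_t$ in cycles whose lengths are powers of $p$ not exceeding $\rho$. Hence $U_{t_0}$ acts trivially on every $\mathcal X_t$.

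Let $Q\in\mathcal X_{t_0}$ and $t\ge t_0$. By (CP), $Q\cap kU_t$ is the intersection of the $U_{t_0}$-conjugates of a prime $\mathfrak q$. Then $P\cap kU_t$ is the intersection of the $G$-conjugates of $\mathfrak q$. These form a finite orbit, so they are pairwise incomparable, and therefore $\mathfrak q\in\mathcal X_t$. Thus $U_{t_0}$ fixes $\mathfrak q$, and $Q\cap kU_t=\mathfrak q$ is prime. Replace $U$ by $U_{t_0}$. ∎

*Proof of Theorem C.* (1) Take $U$ and $Q$ as in Lemma 4.1, and let $S$ be the stabiliser of $Q$. By (CP), $P=T^G$ for a prime $T$ of $kS$ with $T\cap kU=Q$. Theorem 3.1, applied to $(S,U,T)$, shows that $\nabla(T)$ controls $T$.

(2) The hypothesis passes to $G/P^\dagger$, and the conclusion lifts from that quotient. So assume that $P$ is faithful, and keep the notation of (1).

By Lemma 3.5, $Q^\dagger=T^\dagger\cap U=\exp(L\cap\mathfrak n)$ for an ideal $\mathfrak n$ of $\mathfrak g$. By hypothesis this subgroup is normal in $G$. So $Q^\dagger-1$ lies in every conjugate of $Q$, and hence in $P$. It follows that $\mathfrak n=0$.

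Lemma 3.5 now gives $\nabla(T)=S\cap\Delta(G)$. Hence $\Delta(G)$ controls $TkG$ and all its conjugates. By Lemma 2.2, it controls their intersection $P$. ∎

## 5. Simple Lie algebras: proof of Theorem A

Since $\mathfrak g$ is simple, every closed normal subgroup of $G$ is open or finite, and the finite ones are trivial by assumption. The subgroup $\Delta(G)=\ker\operatorname{Ad}$ is not open, so it is trivial.

Let $P$ be a prime of $kG$. If $P^\dagger$ is open, then $P$ has finite codimension. Otherwise $P^\dagger=1$. Then Theorem C(2) shows that the trivial subgroup controls $P$, so $P=0$.

A non-zero proper ideal $I$ of the noetherian ring $kG$ contains a finite product of primes that contain $I$. Each of these primes has finite codimension. All ideals are finitely generated on either side, so the product also has finite codimension. Hence so does $I$.

Now let $I$ be a non-zero ideal of $KG$. Put $I_0=I\cap\mathcal OG$, and let $\pi$ be a uniformiser of $\mathcal O$. Scaling a non-zero element of $I$ by a power of $\pi$ shows that $I_0\not\subseteq\pi\mathcal OG$. By the case just proved, $\mathcal OG/(I_0+\pi\mathcal OG)$ is finite. The topological Nakayama lemma shows that the compact $\mathcal O$-module $\mathcal OG/I_0$ is finitely generated. Hence $\dim_KKG/I<\infty$. ∎

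*Remark.* Suppose that $\mathfrak g$ is simple but $G$ may have finite normal subgroups, as for $\mathrm{SL}_n(\mathbb Z_p)$. Then every prime of $kG$ or $KG$ is minimal or has finite codimension. To see this, apply Theorem A to an open normal uniform subgroup $U$. A prime that meets $kU$ (respectively $KU$) in zero is minimal, by [Pa, Theorem 16.2].

## 6. $p$-valuable groups: proof of Theorem B

Let $G$ be $p$-valuable, with centre $Z$. We use the following standard facts from [La]; see also [JW, §2].

- The group $G$ has unique $p$-th roots. Hence $\Delta(G)=Z$, and $Z$ is isolated.
- The map $N\mapsto\operatorname{Lie}N$ is an inclusion-preserving bijection from the isolated normal subgroups to the ideals of $\mathfrak g$. Each such quotient $G/N$ is $p$-valuable.
- The ring $E[[G]]$ is a domain for every field $E$ of characteristic $p$.

In addition, $P^\dagger$ is isolated for every prime $P$ of $kG$ [A3, Lemma 5.2].

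Let $Z_1$ be a closed central subgroup. A continuous section of $G\to G/Z_1$ identifies $kG$, as a $kZ_1$-module, with a direct product of copies of the noetherian ring $kZ_1$. In particular, $kG$ is faithfully flat over $kZ_1$.

The next lemma is essentially [A3, Theorem 8.6]. We include a short proof.

**Lemma 6.1.** *If $\mathfrak p$ is a prime of $kZ$, then $\mathfrak pkG$ is completely prime, $\mathfrak pkG\cap kZ=\mathfrak p$, and $(\mathfrak pkG)^\dagger=\mathfrak p^\dagger$.*

*Proof.* The second statement follows from faithful flatness. The third then follows because $\mathfrak pkG$ maps to zero in $k[[G/Z]]$.

The ring $D=kZ/\mathfrak p$ is a noetherian local domain with residue field $k$. It has a valuation $v:D\to\mathbb N\cup\{\infty\}$ that is positive on the maximal ideal and finite on $D\setminus\{0\}$. Put $D_i=\{v\ge i\}$. Then $\operatorname{gr}D$ is a domain with finite-dimensional graded pieces.

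As a $D$-module, $\Lambda=kG/\mathfrak pkG$ is a product of copies of $D$, and $D_i\Lambda$ is the corresponding product of copies of $D_i$. So the two-sided ideals $D_i\Lambda$ form a separated filtration, with graded ring $\operatorname{gr}D\otimes_kk[[G/Z]]$. This ring embeds in the domain $E[[G/Z]]$, where $E=\operatorname{Frac}(\operatorname{gr}D)$. Hence $\Lambda$ is a domain. ∎

*Proof of Theorem B.* Every ideal of $\mathfrak g$ is the Lie algebra of a normal subgroup, so Theorem C(2) applies. Since $\Delta(G)=Z$, this proves (1). Applying (1) to $G/P^\dagger$, and Lemma 6.1 to the groups $G/N$, proves (2) and (3).

For (4) we use the analogue of Roseblade's height function, as in [W, §3.1]. For faithful $\mathfrak p$, put
$$\lambda(P(N,\mathfrak p))=\ell(N)+\operatorname{ht}\mathfrak p.\tag{4}$$
We need one consequence of flatness:

**(F)** If $Z_1\le Z_2$ are free abelian pro-$p$ groups of finite rank and $\mathfrak p$ is a prime of $kZ_1$, then every minimal prime over $\mathfrak pkZ_2$ has height $\operatorname{ht}\mathfrak p$.

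The prime $P(N,\mathfrak p)$ is also defined when $\mathfrak p$ is not faithful, and (4) still holds. To check this we may take $N=1$. The group $N'=\mathfrak p^\dagger$ is central, so $\ell(N')=\dim N'$. The image $\bar{\mathfrak p}$ of $\mathfrak p$ in $k[[Z/N']]$ has height $\operatorname{ht}\mathfrak p-\dim N'$. By faithful flatness, the pair attached to $\mathfrak pkG$ is $(N',\bar{\mathfrak p}\,k[[Z(G/N')]])$. So (F) gives $\lambda(\mathfrak pkG)=\operatorname{ht}\mathfrak p$, as required.

Let $P\subsetneq P'$ be adjacent primes. We show that $\lambda(P')=\lambda(P)+1$. Passing to $G/P^\dagger$ lowers both values by $\ell(P^\dagger)$. So we may assume that $P=\mathfrak pkG$ is faithful. Put $\mathfrak q=P'\cap kZ$.

*Case $\mathfrak q\ne\mathfrak p$.* By Lemma 6.1, $P'=\mathfrak qkG$, and $\mathfrak p\subsetneq\mathfrak q$ are adjacent in the power series ring $kZ$. So $\lambda(P')=\operatorname{ht}\mathfrak q=\operatorname{ht}\mathfrak p+1$.

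*Case $\mathfrak q=\mathfrak p$.* By (1), $P'$ is not faithful. Also $P'^\dagger\cap Z=\mathfrak p^\dagger=1$. Choose an isolated normal subgroup $N\subseteq P'^\dagger$ with $\ell(N)=1$. Then $Z$ embeds in $Z'=Z(G/N)$. The image of $P'$ meets $kZ'$ in a prime containing $\mathfrak p$, and this prime contains a minimal prime $\mathfrak p'$ over $\mathfrak pkZ'$. Then
$$P\subsetneq P(N,\mathfrak p')\subseteq P',$$
so $P'=P(N,\mathfrak p')$. By (4) and (F), $\lambda(P')=1+\operatorname{ht}\mathfrak p$.

Thus the length of a saturated chain of primes is the difference of the values of $\lambda$ at its ends. So $kG$ is catenary. Since $kG$ has finite Krull dimension and $\lambda(0)=0$, the function $\lambda$ is the height. ∎

## 7. Characteristic zero: proof of Theorem D

We recall the definitions from [J, Definition 1.1]. A prime $P$ of $\mathbb Z_pG$ is *standard* if there is an isolated normal subgroup $N\subseteq P^\dagger$ such that the image of $P$ in $\mathbb Z_p[[G/N]]$ is centrally generated. It is *virtually standard* if $P\cap\mathbb Z_pV$ is a finite intersection of standard primes for some open normal subgroup $V$.

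Let $p$ be odd, and put $\zeta=1+p$ and $\eta=\zeta^p$. Let $H\cong\mathbb Z_p^3$ have basis $x,y,z$, written multiplicatively. Below, angle brackets denote closed subgroups. Let $G=H\rtimes\langle\gamma\rangle$, where $\langle\gamma\rangle\cong\mathbb Z_p$ acts by
$$\gamma x\gamma^{-1}=xz^p,\qquad\gamma y\gamma^{-1}=y^{\eta},\qquad\gamma z\gamma^{-1}=z.$$
This group is metabelian, torsion-free and powerful, hence uniform. The centre of every open subgroup lies in $\langle z\rangle$.

Define a continuous surjective ring homomorphism $\psi:\mathbb Z_pH\to\mathbb Z_p[[X]]$ by
$$\psi(x)=1+X,\qquad\psi(y)=\exp\big(p(1+X)\big),\qquad\psi(z)=\zeta.$$
Let $\sigma$ be the continuous automorphism of $\mathbb Z_p[[X]]$ with $\sigma(1+X)=\eta(1+X)$. Checking on $x$, $y$ and $z$ shows that $\psi(\gamma f\gamma^{-1})=\sigma(\psi(f))$ for all $f$. So $\ker\psi$ is $G$-stable, and $P=(\ker\psi)\mathbb Z_pG$ is a two-sided ideal.

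*The ideal $P$ is completely prime.* As a left $\mathbb Z_pH$-module,
$$\mathbb Z_pG/P\cong\prod_{i\ge0}\mathbb Z_p[[X]]\,(\gamma-1)^i.$$
So this ring is $p$-torsion-free and $p$-adically separated. Since $\ker\psi+(p)=(p,y-1,z-1)$, its reduction modulo $p$ is
$$\mathbb F_p[[G/\langle y,z\rangle]]\cong\mathbb F_p[[\mathbb Z_p^2]],$$
which is a domain. Hence $\mathbb Z_pG/P$ is a domain.

*The ideal $P$ is faithful.* Reduction modulo $p$ gives $P^\dagger\subseteq\langle y,z\rangle$. The element $\psi(y^bz^c)=\zeta^c\exp(bp(1+X))$ equals $1$ only if $b=c=0$.

*The ideal $P$ is not virtually standard.* Let $V$ be any open subgroup, and put $P_V=P\cap\mathbb Z_pV$. This is a faithful prime of $\mathbb Z_pV$. Suppose that $Z(V)$ controls it. Then $P_V\subseteq(z-\zeta)\mathbb Z_pG$. This ideal meets $\mathbb Z_pW$ in zero, where $W=V\cap\langle x,y\rangle\cong\mathbb Z_p^2$. So $\psi$ is injective on $\mathbb Z_pW$, a ring of Krull dimension $3$.

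But $W$ contains some $x^{p^n}$, so $\mathbb Z_p[[X]]$ is finite over $\psi(\mathbb Z_pW)$. That image therefore has Krull dimension $2$, a contradiction. Hence $Z(V)$ does not control $P_V$. In particular, $Z(G)$ does not control $P$.

The centre of $\mathbb Z_pV$ is $\mathbb Z_p[[Z(V)]]$ by [A1, Corollary A]. So the faithful prime $P_V$ is not standard. A prime that is a finite intersection of primes equals one of them, so $P_V$ is not a finite intersection of standard primes either. ∎

## References

- **[A1]** K. Ardakov, *The centre of completed group algebras of pro-$p$ groups*, Doc. Math. 9 (2004).
- **[A2]** K. Ardakov, *The controller subgroup of one-sided ideals in completed group rings*, Contemp. Math. 562 (2012).
- **[A3]** K. Ardakov, *Prime ideals in nilpotent Iwasawa algebras*, Invent. Math. 190 (2012); arXiv:1108.0371.
- **[AB]** K. Ardakov and K. A. Brown, *Ring-theoretic properties of Iwasawa algebras: a survey*, Doc. Math., Extra Volume Coates (2006); arXiv:math/0511345.
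- **[AW1]** K. Ardakov and S. Wadsley, *$\Gamma$-invariant ideals in Iwasawa algebras*, arXiv:0808.2311.
- **[AW2]** K. Ardakov and S. Wadsley, *Verma modules for Iwasawa algebras are faithful*, arXiv:1308.5104.
- **[AWZ]** K. Ardakov, F. Wei and J. J. Zhang, *Reflexive ideals in Iwasawa algebras*, arXiv:0710.0624.
- **[C]** C.-L. Chai, *A rigidity result for $p$-divisible formal groups*, Asian J. Math. 12 (2008).
- **[DDMS]** J. Dixon, M. du Sautoy, A. Mann and D. Segal, *Analytic pro-$p$ groups*, 2nd ed., Cambridge University Press, 1999.
- **[J]** A. Jones, *Primitive ideals in rational, nilpotent Iwasawa algebras*, arXiv:2102.04165.
- **[JW]** A. Jones and W. Woods, *New directions in the study of prime ideals in rational, nilpotent Iwasawa algebras*, arXiv:2603.26626.
- **[La]** M. Lazard, *Groupes analytiques $p$-adiques*, Publ. Math. IHÉS 26 (1965).
- **[LP]** M. Lorenz and D. S. Passman, *Prime ideals in group algebras of polycyclic-by-finite groups*, Proc. London Math. Soc. 43 (1981).
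- **[LvO]** H. Li and F. van Oystaeyen, *Zariskian filtrations*, Kluwer, 1996.
- **[M]** S. Mann, *Faithfulness of highest-weight modules for Iwasawa algebras in type D*, arXiv:2410.20246.
- **[Pa]** D. S. Passman, *Infinite crossed products*, Academic Press, 1989.
- **[R]** J. E. Roseblade, *Prime ideals in group rings of polycyclic groups*, Proc. London Math. Soc. 36 (1978).
- **[W]** W. Woods, *On the catenarity of virtually nilpotent mod-$p$ Iwasawa algebras*, arXiv:1708.06143.
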